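\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbf R}\def\Z{\mathbf Z}\def\C{\mathbf C}\def\E{\mathbf E}
\def\CA{\mathcal A}\def\CD{\mathcal D}\def\CE{\mathcal E}\def\CF{\mathcal F}
\def\CG{\mathcal G}\def\CH{\mathcal H}\def\CK{\mathcal K}\def\CL{\mathcal L}
\def\CN{\mathcal N}\def\CO{\mathcal O}\def\CQ{\mathcal Q}\def\CS{\mathcal S}
\def\av{\mathfrak m}\def\sK{\mathsf K}\def\br{\mathbf r}\def\bp{\mathbf p}
\let\eps\varepsilon\let\phi\varphi
\def\nn#1{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

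\begin{document}
\title{The KPZ equation from a fixed Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a chain of identical beads in the plane, with fixed stretching and bending energies, which evolves by Newton's equations from its Gibbs state. We show that if the temperature $T$ and the tension $F$ tend to zero with $T$ somewhat larger than $F^{15/4}$, then the sound mode converges to the derivative of the stationary Cole--Hopf solution to the KPZ equation.

The Hamiltonian contains no disorder and no small parameter, and no noise is added to the dynamics. The limiting white noise is generated by the Wick square of the transverse fluctuations, as in variance blowup. The viscosity comes from the reaction of these fluctuations to the sound wave.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

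Hairer showed in \cite{Hai} that a nonlinear equation can manufacture its own noise. If the KPZ equation is forced by a very rough Gaussian field of vanishing amplitude, then the field itself disappears in the limit, but a Wick square built from it survives as a new space-time white noise. This mechanism has since been established for other noises and equations \cite{GT,GH,DG}, and for a dispersive equation with random initial data \cite{LLOT}. In these works the nonlinearity creates only the noise. Any dissipation in the limit is already present in the model.

There is a classical situation in which the nonlinearity is expected to create both. Nonlinear fluctuating hydrodynamics, due to van Beijeren \cite{vB} and Spohn \cite{Spo}, predicts that sound in a one-dimensional Hamiltonian system in equilibrium is described by the stochastic Burgers equation
\begin{equation}\label{e:SBE}
\partial_t u=\partial_x^2u+\lambda\,\partial_x(u^2)+\sqrt2\,\partial_x\xi\;,
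\end{equation}
with $\xi$ a space-time white noise. This is the equation for the slope of a solution to the KPZ equation. In that theory the first and last terms on the right are postulated. The rigorous derivations for anharmonic chains in \cite{ABGS,GoH,HO} obtain them by adding random exchanges to Newton's equations. The closest to our result is that of Hayashi and Olla \cite{HO}, who derive \eqref{e:SBE} for the sound modes of a weakly anharmonic chain with random exchanges of momenta. For deterministic lattice dynamics there are derivations of kinetic behaviour \cite{LS,VW}, and of the heat equation under an external chaotic forcing \cite{CLO}.

In this article we derive \eqref{e:SBE} from Newton's equations for a standard model of a semiflexible polymer. Only the thermodynamic state varies in the limit. We do not know of an earlier result of this kind for an anharmonic chain with a fixed, translation invariant Hamiltonian.

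\subsection{The semiflexible chain}

We index beads by $j\in\Z$ and bonds by $x\in\Z+\frac12$, and we identify the plane with $\C$. The state consists of momenta $\bp_j\in\C$ and bond vectors $\br_x=\ell_xe^{i\vartheta_x}$, both periodic with period $L$. Writing $\nabla f_y=f_{y+1/2}-f_{y-1/2}$, the energy and the equations of motion are
\begin{equation}\label{e:H}
H=\sum\Bigl(\tfrac12|\bp|^2+U(\ell)+B(\nabla\vartheta)\Bigr)\;,\qquad
\dot\br=\nabla\bp\;,\qquad \dot\bp=\nabla\frac{\partial H}{\partial\br}\;.
\end{equation}
We assume that $U$ is smooth on $(0,\infty)$, that $U(1)=0$, $U''(1)=1$ and $U>0$ away from $1$, that $U(\ell)\to\infty$ as $\ell\to0$, and that $\liminf_{\ell\to\infty}U(\ell)/\ell>0$. We assume that $B$ is smooth, even and $2\pi$-periodic, with $B\ge B(0)=0$. We set
\[
\lambda=U'''(1)\;,\qquad \kappa=B''(0)\;,
\]
and we require $0<\kappa<\frac14$, which says that bending waves are slower than sound. An example is $U(\ell)=(\ell-1)^2/2\ell$ with $B=\kappa(1-\cos)$.

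The initial condition is drawn from the invariant measure
\[
\mu\propto\exp\Bigl(-\frac1T\Bigl(H-F\sum\re\br_x\Bigr)\Bigr)\,d\bp\,d\br\;,
\]
and this is the only source of randomness. Let $\ell_F$ be the solution to $U'(\ell_F)=F$ close to $1$, and set
\begin{equation}\label{e:scales}
\eps=\frac{32F^5}{T}\;,\qquad \tau=\frac{T}{32F^{15/2}}\;,\qquad
v=\sqrt{U''(\ell_F)}-\frac{T}{32\sqrt\kappa\,F^{3/2}}\;.
\end{equation}
For $\phi\in\CS(\R)$, the right-moving sound mode is
\[
u^F_t(\phi)=\sqrt{\frac{\eps}{2T}}\sum_{j\in\Z}\re\bigl(\bp_j-\br_{j+1/2}+\ell_F\bigr)(\tau t)\;\phi\bigl(\eps(j-v\tau t)\bigr)\;.
\]

\begin{theorem}\label{theo:main}
There exists $\delta>0$ with the following property. Fix $U$ and $B$ as above, and let $F\to0$ with
\[
T/F^{15/4}\to\infty\;,\qquad T\le F^{15/4-\delta}\;,\qquad L\ge F^{-4}\;.
\]
Then the finite-dimensional distributions of $(u^F_t(\phi))_{t\ge0,\,\phi\in\CS}$ converge to those of the stationary Cole--Hopf solution to \eqref{e:SBE} on $\R$, whose law at each time is standard white noise.
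\end{theorem}

\begin{remark}
There is no upper bound on $L$. If $\lambda=0$, the limit is understood as the Ornstein--Uhlenbeck process. If $\lambda\ne0$, its two-point function spreads like $t^{2/3}$ \cite{BQS}, which is the broadening of the sound peak predicted in \cite{vB,Spo}.
\end{remark}

\begin{remark}
Theorem~\ref{theo:main} is a low temperature result, and it does not settle the conjecture of \cite{vB,Spo} at fixed $(T,F)$. The exponent $15/4$ marks the point where lattice dispersion becomes negligible: its coefficient in our scaling is of order $\tau\eps^3\asymp F^{15/2}/T^2$. The upper bound on $T$ comes from the proof.
\end{remark}

\subsection{The mechanism}

The tension in a bond is determined by its length $\ell\approx\re\br+\vartheta^2/2$. The longitudinal motion is therefore forced by $\vartheta^2$. The field $\vartheta$ is almost Gaussian, tends to zero, and has correlation length $F^{-1/2}\ll\eps^{-1}$. In the frame of the sound wave its Wick square becomes a space-time white noise, as in \cite{Hai}. The sound wave also acts back on $\vartheta$. A longitudinal phonon of wave number $k\ll F$ decays into two flexural phonons at rate $\nu k^2$, with $\nu=T/(32F^{5/2})$. This decay channel is well known in the physics of nanotubes \cite{DEG,BNPR}. The scales \eqref{e:scales} balance the viscosity $\nu$ against the nonlinearity.

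The difficulty is that the field generating the noise belongs to the same reversible dynamics as the solution. Moreover, $\tau$ exceeds the lifetime of the phonons with $k\asymp F$ by a power of $F$, so we cannot use perturbation theory up to time $\tau$. The proof has three steps.

First, we expand the resolvent of the Liouville operator on a shorter time scale (Section~\ref{sec:tool}). A single operator bound controls all orders. It is modelled on the graded sector condition for stochastic dynamics \cite{LY,SVY}, with the modulus of the free Liouvillian in place of the Dirichlet form.

Second, we pass to long times by causality (Section~\ref{sec:noise}). Up to a time derivative and a small error, the forcing plus the friction can be written in terms of flexural phonons lying \emph{ahead} of the sound wave. Since nothing travels appreciably faster than sound, these are almost independent of the whole past of the wave. This gives a martingale approximation in the spirit of \cite{Gor}.

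Third, the same argument applies backwards in time, with the friction reversed. Subtracting the two decompositions gives a Hamiltonian substitute for the forward-backward martingale trick of \cite{LZ,GuJ}. It shows that every limit point is an energy solution \cite{GJ,GuJ}, and these are unique by \cite{GP} (Section~\ref{sec:conv}).

\subsection{Notations}

We change the units of length and time so that $\ell_F=U''(\ell_F)=1$. This multiplies $T$, $F$, $\kappa$, $\lambda$, $\tau$ and $v$ by factors $1+O(F)$. In the new units we write $T=\alpha^2$ and $F=c^2$, so that $\tau\eps^3\to0$ and
\begin{equation}\label{e:rel}
v=1-\frac{\alpha^2}{32\sqrt\kappa\,c^3}+O\Bigl(\frac{\alpha^2}c\Bigr)\;,\quad
\frac{\tau\eps^2\alpha^2}{32c^5}=1+O(c^2)\;,\quad
\frac{\tau\eps^{3/2}\alpha}{\sqrt{32}}=1+O(c^2)\;.
\end{equation}
We write $X\prec Y$ if $X\lesssim c^{-C\delta}Y$ with an absolute constant $C$, and $X\approx Y$ if $X\prec Y\prec X$. This notation absorbs logarithms. We take $\delta$ so small that the finitely many strict inequalities between exponents used below are unaffected. One has
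\[
\alpha^2\approx\tau^{-1}\approx c^{15/2}\;,\qquad \eps\approx c^{5/2}\;,\qquad 1-v\approx c^{9/2}\;,
\]
and we introduce the auxiliary scales
\[
h=c^{9/8}\;,\quad \eta=(h\tau)^{-1}\approx c^{51/8}\;,\quad D=c^{-5.04}\;,\quad k_1=c^{1.7}\;,\quad p_1=c^{0.1}\;.
\]
Until the last step of the proof, $L$ is even and $L\asymp c^{-8}$. We write $\|\cdot\|_q$ for the norm in $L^q(\mu)$, and bounds involving $q$ hold for every $q<\infty$. We also set $\av f_y=(f_{y+1/2}+f_{y-1/2})/2$.

\section{The generator}

\subsection{Gaussian coordinates}

We measure momenta in a frame which turns with the chain, by setting
\[
\br=(1+\alpha r)e^{i\alpha\theta}\;,\qquad w=\nabla\theta\;,\qquad
\bp=\alpha\varpi e^{i\alpha\av\theta}\;,\qquad\varpi=a+ib\;.
\]
With $\mathsf C=\cos(\alpha w/2)$, $\mathsf S=2\sin(\alpha w/2)$ and $f=U'(\ell)-i\ell^{-1}\nabla B'(\alpha w)$, the equations \eqref{e:H} read
\[
\dot r+i\ell\dot\theta=\nabla(\mathsf C\varpi)+i\av(\mathsf S\varpi)\;,\qquad
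\dot\varpi=\alpha^{-1}(\mathsf C\nabla f+i\mathsf S\av f)-i\alpha\varpi\,\av\dot\theta\;.
\]
The vector field is thus a smooth local function of $(r,a,b,w)$, and
\begin{equation}\label{e:eom}
\begin{aligned}
\dot r&=\nabla a-\alpha\av(wb)+O(\alpha^2)\;, &\dot\theta&=\nabla b+O(\alpha)\;,\\
\dot a&=\nabla r+\alpha\bigl(\tfrac\lambda2\nabla r^2+\kappa w\av\nabla w+b\av\nabla b\bigr)+O(\alpha^2)\;,\quad
&\dot b&=(c^2-\kappa\nabla^2)w+O(\alpha)\;.
\end{aligned}
\end{equation}
Note that $w\av\nabla w$ and $b\av\nabla b$ are discrete gradients. We replace $r$ by the variable $\rho$ determined by
\begin{equation}\label{e:rho}
r=\rho-\alpha\bigl(\tfrac\lambda6\rho^2+\tfrac12c^2\theta^2+\tfrac\lambda3-1\bigr)\;.
\end{equation}
Let $\mu_0$ be the Gaussian measure with density proportional to $\exp(-\frac12\sum(a^2+b^2+\rho^2+c^2\theta^2+\kappa w^2))$. We write $\E_0$ and $\|\cdot\|$ for its expectation and its $L^2$ norm. Under $\mu_0$ the variables $a,b,\rho,w,\sqrt c\,\theta$ have bounded variances and correlation length $O(1/c)$. Let $\CG$ be the event that all of them are bounded by $c^{-\delta}$.

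\begin{lemma}\label{lem:gauss}
On $\CG$, the density $d\mu/d\mu_0$ is proportional to $\exp(-\alpha^2H_2+R)$ with $|R|\prec\alpha^3L$. Here $H_2$ is a centred sum of translates of a local polynomial of degree four, and $\|H_2\|\lesssim(L/c)^{1/2}$. Furthermore, $d\mu/d\mu_0=1+O(c^{2.9})$ on a subset of $\CG$ which has probability $1-O(c^\infty)$ under both measures.
\end{lemma}

\begin{proof}
We first show that $\mu(\CG^c)=O(c^\infty)$. The variables $a,b$ are exactly Gaussian. Given the angles, the lengths are independent with densities $Z(\vartheta)^{-1}\ell\exp(-(U(\ell)-c^2\ell\cos\vartheta)/\alpha^2)$. By Laplace's method they are concentrated at scale $\alpha$ around $1+O(c^2\vartheta^2)$, so it suffices to control the angles. These have the symmetric transfer kernel
\[
\sK(\vartheta,\vartheta')=\sqrt{Z(\vartheta)Z(\vartheta')}\,e^{-B(\vartheta-\vartheta')/\alpha^2}\;.
\]
Fix a small $\vartheta_0$ and let $E=\{|\vartheta|>\vartheta_0\}$. On $E$ we have $Z\le Z(0)e^{-c^2/C\alpha^2}$, while $\|\sK\|_{\rm op}\gtrsim\alpha Z(0)$. Since $L$ is even,
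\[
\mu(\vartheta_x\in E)=\frac{\tr(\mathbf 1_E\sK^L)}{\tr\sK^L}\le\frac{\|\mathbf 1_E\sK\|_{\rm HS}^2}{\|\sK\|_{\rm op}^2}=O(c^\infty)\;.
\]
If no angle lies in $E$, then $B''\ge\kappa/2$ and $-(\log Z)''\ge c^2/2\alpha^2$. Conditionally on this event the law of $\theta$ is even, and the Brascamp--Lieb inequality \cite[Thm~5.1]{BL} bounds the moments of $w_j$ and $\sqrt c\,\theta_x$ by constants. A union bound gives the claim.

We now expand the logarithm of the density, including the Jacobian $\prod(1+\alpha r)(1-\alpha\lambda\rho/3)$. The choice \eqref{e:rho} cancels the terms of order $\alpha$. The terms of order $\alpha^2$ are local polynomials in $\rho,w,\sqrt c\,\theta$ with bounded coefficients, which proves the first statement.

Since $\alpha^2\|H_2\|\prec c^3$, hypercontractivity gives $\mu_0(\alpha^2|H_2|>c^{2.9})=O(c^\infty)$ and $\mu_0(\alpha^2|H_2|>1)\le e^{-1/c}$. On $\CG$ we have $\alpha^2|H_2|\prec\alpha^2L\approx c^{-1/2}$, so these two events remain negligible after reweighting. This proves the second statement.
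\end{proof}

An \emph{observable} is a polynomial $G$ in $(\rho,a,\theta,b)$ whose degree is bounded independently of $c$. Let $\CH$ be the differential operator with constant coefficients such that $\E_0\CH G=\E_0H_2G$. Its norm on observables is $O(\|H_2\|)$. Let $\Upsilon$ be a smooth cutoff which equals $1$ on $\CG$, is supported in $2\CG$, and has derivatives bounded by powers of $1/c$. We turn $G$ into a function on phase space by setting
\[
[G]=\Upsilon\,(G+\alpha^2\CH G)\;.
\]
By Lemma~\ref{lem:gauss} and hypercontractivity, $\|[G]\|_q\lesssim\|G\|$. We expand the Liouville operator in the coordinates $(\rho,a,\theta,b)$ as $\CL=\CL_0+\alpha\CL_1+\alpha^2\CL_2+\dots$

\begin{lemma}\label{lem:gen}
One has $\CL_1=\CA-\CA^*$, where $\CA$ maps the $n$th Wiener chaos of $\mu_0$ into the $(n+1)$st, with norm $O_n(1)$. For every observable $G$,
\begin{equation}\label{e:gen}
\bigl\|\CL[G]-[(\CL_0+\alpha\CL_1)G]\bigr\|_q\prec\alpha^2c^{-1}\|G\|\;.
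\end{equation}
\end{lemma}

\begin{proof}
The invariance of $\mu$ holds order by order in $\alpha$. It gives
\[
\E_0\CL_0G=\E_0\CL_1G=0\;,\qquad \E_0\CL_2G=\E_0H_2\CL_0G=\E_0(\CH\CL_0-\CL_0\CH)G\;.
\]
Thus $\CL_1$ is antisymmetric. Being a quadratic vector field, it changes the order of a chaos by $1$, $-1$ or $-3$, and antisymmetry excludes $-3$.

Write $\CL_1$ and $\CL_2$ as normally ordered sums of products of creation and annihilation operators. Their coefficients are local polynomials in $\rho,a,b,w,c\theta$, which are images of white noises under bounded Fourier multipliers. Each term therefore has a bounded kernel and conserves the total wave number. By Cauchy--Schwarz, it is bounded on each chaos provided that it contains at least one operator of each kind. The remaining terms of $\CL_2$ contain only annihilation operators, so they form an operator with constant coefficients. By the last identity above, this operator is $\CH\CL_0-\CL_0\CH$. It cancels in \eqref{e:gen}.

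On $2\CG$, the part of the vector field of order $\alpha^3$ and higher has Cameron--Martin norm $\prec\alpha^3\sqrt L$. The other terms involving $\CH$ are $\prec\alpha^3(L/c)^{1/2}\|G\|$. Both contributions are within the bound \eqref{e:gen}. Finally, derivatives of $\Upsilon$ contribute $O(c^\infty)\|G\|$.
\end{proof}

\subsection{Phonons}

For $k\in\frac{2\pi}L\Z$, taken modulo $4\pi$, set
\[
\omega(k)=2\sin(k/2)\;,\quad m=\sqrt{c^2+\kappa\omega^2}\;,\quad\omega_\perp=\omega m\;,\quad g=\omega/m\;.
\]
Let $s$ be the image of $\theta$ under the Fourier multiplier $m$. The variables
\[
\frac1{\sqrt{2L}}\Bigl(\sum_ja_je^{-ikj}-\sum_x\rho_xe^{-ikx}\Bigr)\;,\qquad
\frac1{\sqrt{2L}}\Bigl(\sum_jb_je^{-ikj}-\sum_xs_xe^{-ikx}\Bigr)
\]
form an orthonormal basis of the first chaos. We call them \emph{longitudinal} and \emph{flexural} phonons. They are eigenvectors of $\CL_0$ with eigenvalues $-i\omega(k)$ and $-i\omega_\perp(k)$. Phonons with $k$ near $0$ move to the right and those with $k$ near $2\pi$ move to the left. The \emph{wave number} $|k|$ is the distance from $k$ to $2\pi\Z$. We will use that
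\begin{equation}\label{e:slow}
m\vee|\omega_\perp'|\le2\sqrt\kappa+2c<1\;,\qquad |g|\lesssim1\;,\qquad|g'|\le c^2/m^3\;,
\end{equation}
and that $|\omega_\perp'|\asymp m\asymp c+|k|$ at small wave numbers.

An element of the $n$th chaos is described by its kernel, a function of $n$ phonons. Up to a combinatorial factor, its norm is the $L^2$ norm of the kernel for the measure $\prod dk/2\pi$, where $\int dk/2\pi$ stands for $L^{-1}\sum_k$. Our integrands vary on scales at least $\eta$, which exceeds $1/L$ by a power of $c$. Upper bounds for integrals therefore apply to these sums. Where we need asymptotics the integrands are smooth, and the difference is $O(c^\infty)$ by Poisson summation.

The operator $\CA$ replaces one phonon $k$ by two phonons $p,p'$ with $p+p'=k$ modulo $2\pi$. We write $V$ for the amplitude of this decay, normalised so that the image of a phonon has squared norm $\int|V|^2dp/2\pi$, summed over unordered pairs. We write $\Delta$ for the sum of the frequencies of $p$ and $p'$ minus the frequency of $k$. When $|k|$ is small, we call the pair \emph{parallel} if $p+p'$ is near $0$ modulo $4\pi$, and \emph{opposite} if it is near $2\pi$.

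\begin{lemma}\label{lem:vertex}
One has $|V|\lesssim1$, and the parity of the number of flexural phonons is conserved. A longitudinal phonon decays into a longitudinal pair with amplitude $|V|\lesssim|k|+|\Delta|$, and into a flexural pair with amplitude
\begin{equation}\label{e:vertex}
V=\pm\frac{i(1+c^2)}{\sqrt8}\bigl(g(p)+g(p')\bigr)+O(|k|)\;.
\end{equation}
The sign depends only on the direction of $k$. For $|k|\le c$, the derivatives of \eqref{e:vertex} of order $n$ are $O(m(p)^{-n})$.
\end{lemma}

\begin{proof}
Parity is conserved because of the symmetry $(\theta,b)\mapsto-(\theta,b)$. By \eqref{e:eom} and \eqref{e:rho}, the quadratic part of $\dot a$ is a gradient, and that of $\dot\rho$ is
\[
\tfrac\lambda3\rho\nabla a-\av(wb)+c^2\theta\nabla b
=\tfrac\lambda6\CL_0\rho^2-(1+c^2)\av(wb)+c^2\nabla(b\,\av\theta)\;.
\]
Gradients contribute $O(|k|)$. The term $\CL_0\rho^2$ contributes a bounded multiple of $\Delta+\omega(k)$. Since $w$ is the image of $s$ under the multiplier $ig$, the term $\av(wb)$ gives \eqref{e:vertex}. All these amplitudes are polynomials in $g$, $c/m$ and trigonometric functions, which gives the derivative bounds.
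\end{proof}

We now pass to the moving frame. Let $K\in(-\pi,\pi]$ denote the sum of the $k$'s of a collection of phonons, modulo $2\pi$. Multiplication of kernels by $e^{iKy}$ is a unitary translation by $y\in\R$, and it commutes with $\CL_0$, $\CL_1$ and $\CH$. We write $G(t)$ for the value of $[e^{iKvt}G]$ on the state of the chain at time $t$. From now on $\CL_0$ includes the term $iKv$. It thus multiplies kernels by $-i\Omega$, where $\Omega$ is the sum of the frequencies minus $vK$. By stationarity and \eqref{e:gen},
\begin{equation}\label{e:ito}
\bigl\|\partial_tG(t)-\bigl((\CL_0+\alpha\CL_1)G\bigr)(t)\bigr\|_q\prec\alpha^2c^{-1}\|G\|\approx c^{1/8}\eta\|G\|\;.
\end{equation}

\section{A tool for time averages}\label{sec:tool}

For a given phonon and $\Omega\in\R$, set
\[
S(\Omega)=\sum\int\frac{|V|^2}{\eta+|\Omega+\Delta|}\,dp\;,
\]
where the sum runs over its decay channels.

\begin{lemma}\label{lem:S}
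There is a constant $\bar k>0$ such that the following bounds hold when $|k|,|\Omega|\le\bar k$.
\begin{enumerate}[label=(\alph*)]
\item For a flexural phonon, $S(\Omega)\prec1$.
\item For a longitudinal phonon with $|\Omega|\le|k|^3/100$, $S(\Omega)\prec c^{-1}$.
\item For a longitudinal phonon with $|k|\le2k_1$, $S(\Omega)\prec c^{-1}(1+|k||\Omega|/\eta)$.
\end{enumerate}
Moreover, for each constant $k'>0$ there is a constant $k''\in(0,k'/2)$ such that $|V|\lesssim|\Delta|$ whenever $|k|\le k''$ and $|p|\vee|p'|>k'$.
\end{lemma}

\begin{proof}
By reflection we can take $k$ near $0$. For a flexural phonon, $\Delta=\omega(p)\pm\omega_\perp(k-p)-\omega_\perp(k)$. By \eqref{e:slow} this is bounded away from zero unless $|p|$ is small, and then $|\partial_p\Delta|\gtrsim1$. This proves (a). A longitudinal phonon has three kinds of decays.

\emph{Opposite pairs.} Here $\Delta=\omega_*(p)+\omega_*(p-k)-\omega(k)$ with $\omega_*\in\{\omega,\omega_\perp\}$. This is bounded away from zero unless $|p|$ is small, and then $|\partial_p\Delta|\gtrsim c$. The contribution is $\prec c^{-1}$.

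\emph{Parallel flexural pairs.} Here $|\Delta|\asymp|k|$ by \eqref{e:slow}, and $|V|\lesssim|g(p)-g(p-k)|+|k|$, so that $\int|V|^2dp\lesssim k^2/c$. If $|\Omega|$ is less than a small multiple of $|k|$, the contribution is $\lesssim|k|/c$. Otherwise it is $\lesssim k^2/c\eta\lesssim|k||\Omega|/c\eta$.

\emph{Parallel longitudinal pairs.} Here
\[
\Delta=4\sin\tfrac k4\,\bigl(\cos\tfrac{2p-k}4-\cos\tfrac k4\bigr)\;,\qquad|V|\lesssim|k|\;.
\]
The set $\{p:|\Omega+\Delta|\le y\}$ has measure $\lesssim(y/|k|)^{1/2}$. The contribution is thus $\lesssim|k|^{3/2}\eta^{-1/2}$, which is $\prec c^{-0.64}$ in case (c). In case (b), both critical values of $\Omega+\Delta$ have modulus $\gtrsim|k|^3$. The measure is then $\lesssim y/k^2$, and the contribution is $\prec1$.

In the situation of the last statement, $|V|\lesssim|k|\lesssim|\Delta|$ in the two parallel channels, while $|\Delta|\gtrsim1$ in all the others.
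\end{proof}

We write $R_z=(z-\CL_0)^{-1}$ and $R=R_\eta$.

\begin{proposition}\label{prop:res}
There is a constant $k_0>0$ with the following property. Call an observable \emph{soft} if all its phonons have wave number at most $k_0$. If $W$ is soft and $\re z=\eta$, then
\[
\Bigl\|\int_0^\infty e^{-zt}W(t)\,dt-(R_zW)(0)\Bigr\|_q\prec c^{1/16}\eta^{-1/2}\bigl\||R_z|^{1/2}W\bigr\|+\alpha\eta^{-1}\|W\|\;.
\]
\end{proposition}

\begin{proof}
Set $\bar k_{100}=\bar k$. Define $\bar k_n$ from $\bar k_{n+1}$ by the last statement of Lemma~\ref{lem:S}, and take $k_0=\bar k_0$. Let $\Pi_n$ be the projection which requires all wave numbers to be at most $\bar k_n$.

For every $\Omega$ we have $|z+i\Omega||z+i(\Omega+\Delta)|\gtrsim\eta(\eta+|\Delta|)$. Lemma~\ref{lem:S}(a) and (b) therefore yield
\begin{equation}\label{e:sector}
\alpha^2\bigl\||R_z|^{1/2}\CA\Pi_n|R_z|^{1/2}\bigr\|_{\rm op}^2\lesssim\alpha^2\eta^{-1}\sup S(0)\prec c^{1/8}\;,
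\end{equation}
and the same bound holds for the adjoint. Since $\CA^*$ at most doubles wave numbers, we also have
\begin{equation}\label{e:N}
(1-\Pi_{n+1})\CL_1\Pi_n=(1-\Pi_{n+1})\CA\Pi_n=\CL_0\CN_n-\CN_n\CL_0\;.
\end{equation}
Here $\CN_n$ has amplitude $iV/\Delta$ on the decays in question, so it is bounded.

Set $\chi_0=R_zW$ and $\chi_{n+1}=\alpha R_z\Pi_{n+1}\CL_1\chi_n$. The norm $\nn\chi=\eta^{-1/2}\||R_z|^{-1/2}\chi\|$ dominates $\|\chi\|$, and \eqref{e:sector} gives $\nn{\chi_n}\prec c^{n/16}\nn{\chi_0}$. Let $G=\sum_{n<100}(1-\alpha\CN_n)\chi_n$. Using \eqref{e:N}, the sum telescopes:
\[
(z-\CL_0-\alpha\CL_1)G=W-\alpha\Pi_{100}\CL_1\chi_{99}
+\sum_{n<100}\bigl(\alpha^2\CL_1\CN_n\chi_n-\alpha\CN_n(z-\CL_0)\chi_n\bigr)\;.
\]
We have $c^{99/16}\le\alpha$, and $\|(z-\CL_0)\chi_n\|\lesssim\alpha\|\chi_{n-1}\|$ for $n\ge1$. The right-hand side therefore differs from $W$ by $\prec\alpha\|W\|+\alpha^2\nn{\chi_0}$. Integrating $\partial_t(e^{-zt}G(t))$ and using \eqref{e:ito}, we obtain
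\[
\Bigl\|\int_0^\infty e^{-zt}W(t)\,dt-G(0)\Bigr\|_q\prec\alpha\eta^{-1}\|W\|+c^{1/8}\nn{\chi_0}\;.
\]
Since $\|G-\chi_0\|\prec c^{1/16}\nn{\chi_0}$, the claim follows.
\end{proof}

We call $W$ \emph{negligible} if $\|\int_s^tW(t')\,dt'\|_q=o(h)$ uniformly over $0\le t-s\le h\tau$. Its integral over a time interval of length $O(\tau)$ then tends to zero.

\begin{corollary}\label{cor:N}
Each of the following conditions implies that $W$ is negligible.
\begin{enumerate}[label=\rm(N\arabic*)]
\item $\|W\|=o(1/\tau)$. This holds if $\|W\|\prec\alpha^2c^{1/20}$.
\item $W=(\CL_0+\alpha\CL_1)\chi$ with $\|\chi\|\prec c^{6/5}$.
\item $W$ is soft, $\|W\|\prec\alpha c^{1/20}$ and $\||R|^{1/2}W\|^2\prec\alpha^2c^{6/5}$.
\item $W=\alpha\CA\chi$ and $\||R|^{1/2}W\|^2\prec\alpha^2c^{6/5}$, where $\chi$ has wave numbers $O(p_1)$, $\|\chi\|\prec c^{6/5}$ and $\|\CL_0\chi\|\prec\alpha c^{1/20}$.
\item $W$ belongs to the third chaos, each of its terms contains a longitudinal phonon, and its kernel is $\prec\alpha^2c^{-1/5}\eps^{-1/2}\mathbf 1_{|K|\lesssim\eps}$.
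\end{enumerate}
\end{corollary}

\begin{proof}
(N1) is immediate and (N2) follows from \eqref{e:ito}. For (N3), let $A(s)=\int_0^\infty e^{-\eta t}W(s+t)\,dt$. By stationarity and Proposition~\ref{prop:res}, $\|A(s)\|_q\prec h^{1/2}c^{3/5}+hc^{1/20}$, which is $o(h)$. It remains to integrate $W=\eta A-\dot A$.

In case (N4), the soft part of $W$ satisfies (N3). As in \eqref{e:N}, the other part equals
\[
(\CL_0+\alpha\CL_1)\alpha\CN\chi-\alpha^2\CL_1\CN\chi-\alpha\CN\CL_0\chi
\]
with $\CN$ bounded, so (N1) and (N2) apply.

For (N5), fix $K$ and write $\Omega=f_1(p)+f_2(p')\pm\omega(K-p-p')$. Let $\sigma$ be the measure of $\{|\Omega|\le y\}$. By Cauchy--Schwarz, the rectangles with all four corners in this set have measure $\gtrsim\sigma^4$. The alternating sum of $\Omega$ over the corners of a rectangle is $\pm8$ times a product of three sines of independent linear forms. Hence $\sigma^4\lesssim y\log^2(1/y)$ for small $y$, so $\sigma\lesssim y^{1/5}$. With $\chi=R_{c^3}W$, this gives $\|c^3\chi\|\prec\alpha^2c^{-1/5}c^{3/10}$. Since $\alpha\le c^3$, (N1) and (N2) apply to the three terms of $W=c^3\chi-(\CL_0+\alpha\CL_1)\chi+\alpha\CL_1\chi$.
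\end{proof}

\section{Convergence of the noise}\label{sec:noise}

\subsection{The damping rate}

Let $\zeta$ be a smooth even cutoff at scale $p_1$, equal to $1$ for $|p|\le p_1$ and to $0$ for $|p|\ge2p_1$. Let $\CE$ be the part of $\alpha\CA$ in which a right-moving longitudinal phonon decays into an opposite flexural pair, with the amplitude multiplied by $\zeta(p)\zeta(p')$. This is the operator that produces the Wick square. For $|k|\le2k_1$, let $J(k,E)\,dE$ be the image of $\alpha^2|V|^2\zeta(p)\zeta(p')\,dp/2\pi$, with $p$ near $0$, under the map $p\mapsto E=\omega_\perp(p)+\omega_\perp(p-k)$. The damping rate and the frequency shift are
\[
\Gamma(k)=\pi J(k,\omega(k))\;,\qquad \Xi(k)=\mathrm{p.v.}\!\int\frac{J(k,E)}{\omega(k)-E}\,dE\;.
\]

\begin{lemma}\label{lem:J}
One has $|\partial_k^n\partial_E^{n'}J|\lesssim\alpha^2c^{-1-n-2n'}$. The Hilbert transform of $J$ in $E$ satisfies the same bounds up to a logarithm. For $|k|\le2k_1$,
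\begin{equation}\label{e:Gamma}
\tau\Gamma(k)\asymp(k/\eps)^2\wedge\tau\alpha^2|k|^{-1/2}\;,
\end{equation}
and in particular $|k|/\eps\lesssim1+\tau\Gamma(k)$. For $|k|\lesssim\eps$,
\begin{equation}\label{e:visc}
\tau\Gamma(k)=(k/\eps)^2+o(1)\;,\qquad\tau\bigl(\omega(k)-vk+\Xi(k)\bigr)=o(1)\;.
\end{equation}
\end{lemma}

\begin{proof}
The derivative bounds follow from Lemma~\ref{lem:vertex} and $\partial_pE\asymp m(p)\ge c$. The solution to $E=\omega(k)$ satisfies $|p|\asymp(|k|/c)\wedge|k|^{1/2}$. There $|V|\asymp|g(p)|$, so $\Gamma\asymp\alpha^2g(p)^2/m(p)$, which is \eqref{e:Gamma}. Its stated consequence holds because $k_1/\eps\approx c^{-0.8}$ while $k_1^{-1/2}=c^{-0.85}$.

Let now $|k|\lesssim\eps$. Replacing $J(k,\cdot)$ by $J(0,\cdot)$ changes $\Gamma$ and $\Xi$ by $\prec\alpha^2\eps c^{-2}\approx\alpha^2c^{1/2}$. By \eqref{e:vertex},
\[
J(0,2\omega_\perp(p))=\frac{\alpha^2(1+c^2)^2g(p)^2\zeta(p)^2}{8\pi\omega_\perp'(p)}\;,
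\]
which is even. We expand $J(0,\cdot)$ and its Hilbert transform to second order at $E=0$. The remainder is $\prec\alpha^2c^{-7}\eps^3\approx\alpha^2c^{1/2}$. Up to errors $o(1/\tau)$, we obtain $\Gamma(k)=\alpha^2k^2/32c^5$ and
\[
\Xi(k)=-k\int\frac{J(0,E)}{E^2}\,dE=-k\,\frac{\alpha^2(1+c^2)^2}{16\pi}\int_{-\pi}^\pi\frac{\zeta^2}{m^4}\,dp
=-k\Bigl(\frac{\alpha^2}{32\sqrt\kappa\,c^3}+O\Bigl(\frac{\alpha^2}c\Bigr)\Bigr)\;.
\]
Now \eqref{e:visc} follows from \eqref{e:rel} and $\tau\eps^3\to0$.
\end{proof}

\subsection{Outgoing observables}

We let $\Gamma$ and $\Xi$ act on kernels additively, so that $\Gamma$ multiplies a kernel with two phonons by $\Gamma(k)+\Gamma(k')$. We set $\CD(\Phi)=\tau\langle\Phi,\Gamma\Phi\rangle$. A real observable $\Phi$ in the chaos of order $n\in\{1,2\}$ is \emph{admissible} if:
\begin{itemize}
\item it contains only right-moving longitudinal phonons, with $|k|\le2k_1$ and $|K|\lesssim\eps$;
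\item its kernel is $O(\eps^{-n/2})$, with derivatives of order $i$ that are $O(c^{-3-4i})$;
\item $\|\Phi\|^2+\CD(\Phi)\lesssim1$.
\end{itemize}
Fix a smooth even function $\psi$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For admissible $\Phi$ we define
\begin{equation}\label{e:Y}
Y^\pm=(\CE\pm\Gamma+i\Xi)\Phi\;,\qquad
\CO^\pm=-\frac1D\int_0^\infty\psi'(t/D)\,e^{\pm t\CL_0}\CE\Phi\,dt\;.
\end{equation}

The observables $\Phi$ and $Y^\pm$ have kernels that are smooth at scale $c^4$. They are therefore \emph{localised}, by which we mean that up to $O(c^\infty)$ they depend only on the sites $|j|\le c^{-5}$. The flexural phonons in $\CE\Phi$ have group velocities $O(p_1)$, whereas the frame moves at speed $v$. By non-stationary phase, the flexural phonons in $\CO^\pm$ are thus located in $\pm[D/2,3D]$, again up to $O(c^\infty)$. The next result says that $Y^\pm$ and $\CO^\pm$ nevertheless have almost the same time integrals.

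\begin{proposition}\label{prop:out}
The observables $Y^\pm-\CO^\pm$ are negligible.
\end{proposition}

\begin{proof}
We treat the upper sign, the other being identical. Let $\chi=\int_0^\infty\psi(t/D)e^{t\CL_0}\CE\Phi\,dt$, so that
\begin{equation}\label{e:corr}
(\CL_0+\alpha\CL_1)\chi=\CO^+-\CE\Phi+\alpha\CA\chi-\alpha\CA^*\chi\;.
\end{equation}
The kernel of $\chi$ is that of $\CE\Phi$ multiplied by
\[
\mathsf r(\Omega)=\int_0^\infty\psi(t/D)e^{-it\Omega}\,dt\;,\qquad|\mathsf r(\Omega)|\lesssim\frac D{1+D|\Omega|}\;.
\]
If $k$ is the phonon that has decayed, then $\Omega=E-\omega(k)+\Omega_0$. Here $\Omega_0$ is the frequency before the decay, and $|\Omega_0|\lesssim\eps k_1^2\le1/D$. By Lemma~\ref{lem:J},
\begin{equation}\label{e:lip}
|J(k,E)-\Gamma(k)/\pi|\lesssim\alpha^2c^{-3}(|\Omega|+D^{-1})\;.
\end{equation}
It follows that $\|\chi\|^2\prec D/\tau+\alpha^2c^{-3}\approx c^{2.46}$. The left-hand side of \eqref{e:corr} is thus negligible by (N2).

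\emph{The term $\alpha\CA\chi$.} We apply Lemma~\ref{lem:S}(a) to the flexural phonons in $\chi$. If $\Phi$ is quadratic, we apply Lemma~\ref{lem:S}(c) to the remaining longitudinal phonon $k'$. We have $\int J\,|\Omega||\mathsf r|^2dE\prec\alpha^2/c$, and $\int|k'||\Phi|^2\lesssim\eps$ by Lemma~\ref{lem:J}. Therefore
\[
\bigl\||R|^{1/2}\alpha\CA\chi\bigr\|^2\prec\frac{\alpha^2}c\Bigl(\|\chi\|^2+\frac{\eps\alpha^2}{c\eta}\Bigr)\prec\alpha^2c^{1.46}\;.
\]
Since $\|\CL_0\chi\|\lesssim\|\CE\Phi\|\lesssim\alpha p_1^{1/2}$, (N4) applies.

\emph{The term $\alpha\CA^*\chi$.} Two phonons merge, and there are three possibilities.

(i) The flexural pair merges into a right-moving phonon. This multiplies the kernel of $\Phi$ by $\int J(k,E)\,\mathsf r(\Omega)\,dE$, summed over its phonons. This integral is the function $E_0\mapsto\pi J(k,E_0)+i\,\mathrm{p.v.}\int J(k,E)(E_0-E)^{-1}dE$, mollified at scale $1/D$ and evaluated at $\omega(k)-\Omega_0$. By Lemma~\ref{lem:J} the result is $(\Gamma+i\Xi)\Phi$, up to an error $\prec\alpha^2c^{-3}/D$ to which (N1) applies.

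(ii) The flexural pair merges into a left-moving phonon. The result $W$ has a kernel $\prec\alpha^2c^{-1}|\Phi|$ and frequency $\Omega_0-2\omega(k)$. Integrating over $k$ (at fixed $K$ in the quadratic case) gives $\||R|^{1/2}W\|^2\prec\alpha^4c^{-2}\eps^{-1}\approx\alpha^2c^3$, so (N3) applies.

(iii) The observable $\Phi$ is quadratic, and $k'$ merges with a flexural phonon. Fix $K$ and the other flexural phonon. Then $\partial_{k'}\Omega=1+o(1)$, so $\int|\mathsf r(\Omega)|\,dk'\prec1$. The result $W$ is thus a flexural pair with kernel $\prec\alpha^2\eps^{-1}\mathbf 1_{|K|\lesssim\eps}$. Its frequency has modulus $\asymp|K|$ if the pair is parallel, and has a derivative of modulus $\gtrsim c$ at fixed $K$ if it is opposite. Hence $\||R|^{1/2}W\|^2\prec\alpha^4\eps^{-2}\approx\alpha^2c^{5/2}$, and (N3) applies again.
\end{proof}

\subsection{The light cone}

We say that a trajectory is \emph{good} on a set of sites if $a,b,r,w,\sqrt c\,\theta$ remain bounded there by $4c^{-\delta}$. Fix a macroscopic time $t_*$. Under $\mu$, the trajectory is good on the whole ring up to time $t_*\tau$ with probability $1-O(c^\infty)$. To see this, let $\Upsilon_j$ be a smooth cutoff of $\bp_j$ and $\br_{j\pm1/2}$ which equals $1$ when the corresponding variables are at most $2c^{-\delta}$ and vanishes when one of them exceeds $4c^{-\delta}$. Then
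\begin{equation}\label{e:flux}
\mu\bigl(\exists t\le t_*\tau:\Upsilon_j(t)=0\bigr)\le\mu(\Upsilon_j\ne1)+t_*\tau\,\E|\CL\Upsilon_j|\lesssim c^{-C}\mu(\Upsilon_j\ne1)^{1/2}\;,
\end{equation}
because the forces on $\bp_j$ are bounded on the support of $\Upsilon_j$ and the neighbouring momenta are Gaussian.

The next lemma is a propagation bound in the tradition of \cite{MPPT}. What matters for us is that the velocity in it is very close to the speed of sound.

\begin{lemma}\label{lem:cone}
Let $s,t\in[0,t_*\tau]$, let $j_0$ be a site, and let $I$ be the interval of radius $|t-s|+c^{-5.01}$ around it. Suppose that two trajectories are good on a neighbourhood of $I$ and agree on $I$ at time $t$. Then their difference at $j_0$ at time $s$ is $O(c^\infty)$.
\end{lemma}

\begin{proof}
Let $\varkappa=c^{5/4}$. Let $e$ be the sum over $I$ of $a^2+r^2+b^2+c^2\theta^2+\kappa w^2$, evaluated on the difference of the trajectories and weighted by $e^{-\varkappa|\cdot-j_0|}$. We sum by parts in the linear part of \eqref{e:eom}. The longitudinal part of $e$ changes at relative rate at most $4\sinh(\varkappa/4)$. The transverse part changes at relative rate at most $4c\sinh(\varkappa/4)+4\sqrt\kappa\sinh(\varkappa/2)$, which is smaller since $\kappa<\frac14$. The nonlinear terms have local Lipschitz constants $\prec\alpha\approx\varkappa^3$. Hence
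\[
|\dot e|\le\varkappa\bigl(1+c^{5/2-C\delta}\bigr)e+c^{-C}e^{-\varkappa(|t-s|+c^{-5.01})}\;,
\]
where the last term comes from the ends of $I$. Since $c^{5/2}|t-s|\prec c^{-5}$, the claim follows from Gr\"onwall's inequality.
\end{proof}

Let $\CF_t$ be the $\sigma$-algebra generated by the state at time $t$ on the sites $|j|\le t+c^{-5.02}$. We call a random variable $Z$ \emph{$s$-causal} if it is bounded by a power of $1/c$ and $\|Z-\E(Z|\CF_t)\|_q=O(c^\infty)$ uniformly over $t\in[s,t_*\tau]$.

If $G$ is localised, then $G(s)$ is $s$-causal. Indeed, resample the state at time $t$ conditionally on $\CF_t$. Both trajectories have law $\mu$, so both are good with probability $1-O(c^\infty)$, and Lemma~\ref{lem:cone} shows that $G(s)$ changes by $O(c^\infty)$. Time integrals up to $s$, polynomials and Lipschitz functions of such variables are also $s$-causal.

\begin{proposition}\label{prop:mart}
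Let $\Phi$ be admissible, let $0\le s<t\le t_*$, and set $M^\pm_{s,t}=\int_{\tau s}^{\tau t}Y^\pm(t')\,dt'$. There is an absolute constant $C$ such that
\begin{equation}\label{e:L4}
\|M^\pm_{s,t}\|_4\le C\sqrt{(t-s)\CD(\Phi)}+o(1)\;.
\end{equation}
If $\Phi$ is linear and $Z$ is $\tau s$-causal with $|Z|\le1$, then
\begin{equation}\label{e:mart}
\E ZM^+_{s,t}\to0\;,\qquad\E Z\bigl((M^+_{s,t})^2-2(t-s)\CD(\Phi)\bigr)\to0\;.
\end{equation}
The same holds for $M^-$ if $Z$ is a bounded Lipschitz function of finitely many localised observables at times in $[\tau t,\tau t_*]$.
\end{proposition}

\begin{proof}
Divide $[\tau s,\tau t]$ into intervals $[t_n,t_{n+1}]$ of equal length $\bar h\tau$, with $\bar h\in[h/2,h]$. Let $d_n$ be the integral of $Y^+$ over the $n$th interval.

\emph{Conditional means.} Let $Z$ be $t_n$-causal and $t'\in[t_n,t_{n+1}]$. Since $(1-v)t'\prec c^{-3}$, the flexural phonons in $\CO^+(t')$ lie at distance at least $D/4$ from the sites that generate $\CF_{t'}$. The correlation length of $\mu_0$ is $O(1/c)$ and $\CO^+$ is a Wick polynomial, so its conditional expectation under $\mu_0$ given these sites is $O(c^\infty)$. We replace $Z$ by $\E(Z|\CF_{t'})$ and compare $\mu$ with $\mu_0$ by Lemma~\ref{lem:gauss}. This gives
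\begin{equation}\label{e:fresh}
|\E Z\,\CO^+(t')|\prec c^{2.9}\|\CO^+\|\|Z\|_{4/3}+O(c^\infty)\;.
\end{equation}
The kernel of $\CO^+$ is that of $\CE\Phi$ times $\mathsf o(D\Omega)$, where $\mathsf o$ is a Schwartz function with $\mathsf o(0)=1$. By \eqref{e:lip}, $\|\CO^+\|\prec(\tau D)^{-1/2}\approx c^{-1.23}/\tau$. Together with Proposition~\ref{prop:out}, this shows that
\begin{equation}\label{e:cond}
|\E Zd_n|\le o(h)\|Z\|_{4/3}+O(c^\infty)\;.
\end{equation}

\emph{Variances.} Let $N=\int_0^{\bar h\tau}e^{t'\CL_0}\CO^+dt'$. By \eqref{e:lip}, $\||R_z|^{1/2}\CO^+\|^2\prec1/\tau$ uniformly over $\re z=\eta$. The error in Proposition~\ref{prop:res} for $W=\CO^+$ is thus $\prec c^{1/16}h^{1/2}$. For large $|z|$ it is also $\prec\alpha\|\CO^+\|/\eta|z|$, as one sees by applying \eqref{e:ito} to $R_z\CO^+$. We invert the Laplace transform by integrating against $e^{z\bar h\tau}dz/2\pi iz$, which costs a logarithm. We obtain
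\[
\|d_n-N(t_n)\|_q=o(h^{1/2})\;.
\]
Using \eqref{e:lip} once more,
\[
\int J(k,E)\,|\mathsf o(D\Omega)|^2\,\frac{4\sin^2(\bar h\tau\Omega/2)}{\Omega^2}\,dE=\bigl(2\bar h\tau+O(D)\bigr)\Gamma(k)+o(h)\;.
\]
Hence $\|d_n\|_4^2\le Ch\CD(\Phi)+o(h)$. If $\Phi$ is linear, then $\|N\|^2=2\bar h\CD(\Phi)+o(h)$. In that case all the phonons in $N$ lie ahead of the cone, and the argument for \eqref{e:fresh} applies to $N^2-\|N\|^2$. For bounded $t_n$-causal $Z$, this gives
\begin{equation}\label{e:var}
\E Z\bigl(d_n^2-2\bar h\CD(\Phi)\bigr)=o(h)\;.
\end{equation}

\emph{Summation.} The partial sums $S_n=\sum_{i<n}d_i$ are $t_n$-causal. Let $A=\max\|S_n\|_4$ and $d=\max\|d_n\|_4$. We expand $(S_n+d_n)^4$, apply \eqref{e:cond} with $Z=S_n^3$, and sum over $n$. This gives
\[
A^4\le o(1)(1+A^3)+C(t-s)h^{-1}(A^2d^2+d^4)\;,
\]
which implies \eqref{e:L4}. Summing \eqref{e:var}, and \eqref{e:cond} for $Z$ and $ZS_n$, gives \eqref{e:mart}.

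For $M^-$ we use the cone opening backwards in time from the site $vt_*\tau$ at time $t_*\tau$. The flexural phonons in $\CO^-$ lie to its left, and the argument is the same.
\end{proof}

\section{Convergence to KPZ}\label{sec:conv}

Let $\phi$ be a real Schwartz function whose Fourier transform has compact support. The observable
\[
u(\phi)=\sqrt{\eps/2}\,\Bigl(\sum_ja_j\phi(\eps j)-\sum_x\rho_x\phi(\eps x)\Bigr)
\]
is admissible, and $\CD(u(\phi))\to\|\phi'\|_{L^2}^2$ by \eqref{e:visc}. We write $M^\pm(\phi)$ for the associated processes. A subscript now denotes macroscopic time, so that $G_t=G(\tau t)$. Let $\varrho$ be the function with Fourier transform $\psi$, let $\varrho_n=n\varrho(n\,\cdot)$, and set
\[
\CQ^n(\phi)=-\int u\bigl(\varrho_n(\cdot-y)\bigr)^2\phi'(y)\,dy\;,\qquad n_1=k_1/\eps\;.
\]
This observable belongs to the second chaos. Its kernel is a constant multiple of
\begin{equation}\label{e:Qn}
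\eps^{-1}\widehat{\phi'}(-K/\eps)\,\psi(k/\eps n)\,\psi(k'/\eps n)\;,
\end{equation}
so that $\|\CQ^n(\phi)\|\lesssim\sqrt n\,\|\phi'\|_{L^2}$.

\subsection{The equation for the sound mode}

\begin{proposition}\label{prop:eq}
With an error that vanishes in every $L^q$,
\[
u_t(\phi)-u_s(\phi)=\int_s^t\bigl(u_{t'}(\phi'')+\lambda\CQ^{n_1}_{t'}(\phi)\bigr)\,dt'+M^+_{s,t}(\phi)+o(1)\;.
\]
\end{proposition}

\begin{proof}
The bound \eqref{e:ito} is too weak for an observable of size one, so we go back to \eqref{e:eom}. Replacing $\rho$ by $r$ changes $u(\phi)$ by $\prec\alpha\eps^{-1/2}$. We differentiate the resulting expression in time and substitute \eqref{e:rho}. In the moving frame the linear terms have size $\lesssim\eps^3+\eps(1-v)$, so $r$ can be replaced by $\rho$ in them. The terms of order $\alpha^3$ are $\prec\alpha^3\eps^{-1/2}$. Up to $o(1)$, the increment of $u(\phi)$ is therefore the time integral of $\CL_0u(\phi)+\alpha Q+\alpha^2Q'$, where
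\[
Q=\sqrt{\eps/2}\,\Bigl(\sum_j\bigl(\tfrac\lambda2\nabla\rho^2+\kappa w\av\nabla w+b\av\nabla b\bigr)_j\phi(\eps j)+\sum_x\av(wb)_x\phi(\eps x)\Bigr)\;,
\]
and $Q'$ is a similar sum of local terms of degrees one and three. The correction $\alpha^2\CH$ in the definition of $[\cdot]$ is harmless here. Indeed, $\CH$ vanishes on linear observables, $\CH Q=\E_0H_2Q$ is a constant of size $O(\eps^{-1/2}c^{-1})$, and $\|\alpha^2\CH Q'\|\prec c^3$.

\emph{The term $Q'$.} Its component in the third chaos is negligible by (N5). Its component in the first chaos comes from finite range linear corrections to the equations for $r$ and $a$. By parity and time reversal, the first of these involves only $a$ and the second only $\rho$. By the symmetry $(\br_x,\bp_j)\mapsto(\br_{-x},-\bp_{-j})$, both have odd kernels. This component is thus $O(\eps)$, and (N1) applies.

The kernel of $Q$ is the kernel of $u(\phi)$ at $K$ times an amplitude $V_Q$. By the proof of Lemma~\ref{lem:vertex}, $V_Q=O(|K|)$ for longitudinal pairs, and $V_Q=V/(1+c^2)+O(|K|)$ for flexural pairs. We split $Q=Q^{\rm lo}+Q^{\rm hi}$ using the multiplier $\zeta(p)\zeta(p')$. We will twice use the identity
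\begin{equation}\label{e:nf}
W=\eta\chi-(\CL_0+\alpha\CL_1)\chi+\alpha\CA\chi-\alpha\CA^*\chi\;,\qquad\chi=RW\;.
\end{equation}

\emph{The term $Q^{\rm hi}$.} On its support, $|\Omega|\gtrsim p_1^2$ for opposite pairs. For parallel pairs, $|\Omega|\gtrsim|K|p_1^2$ and $|V|+|V_Q|\lesssim|K|$. We apply \eqref{e:nf} to $W=\alpha Q^{\rm hi}$. The kernel of $\chi$ is $\lesssim\alpha c^{-1/5}\eps^{-1/2}\mathbf 1_{|K|\lesssim\eps}$, so the first three terms are negligible by (N1), (N2) and (N5). The last term is linear. For either direction of the resulting phonon, its kernel is that of $u(\phi)$ multiplied by
\[
\alpha^2\sum\int\frac{\bar V\,V_Q\,(1-\zeta(p)\zeta(p'))}{\eta+i\Omega}\,\frac{dp}{2\pi}\;.
\]
All channels except opposite flexural pairs contribute $O(\alpha^2\eps p_1^{-2})$. For these pairs, the integrand at $K=\eta=0$ is a multiple of $g^2(1-\zeta^2)/\omega_\perp$, which is odd. They therefore contribute $O(\alpha^2\eps p_1^{-4})$, and (N1) applies.

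\emph{The term $Q^{\rm lo}$.} Its opposite flexural part equals $\alpha^{-1}\CE u(\phi)$, up to an error with amplitude $O(c^2)$. The following parts $W$ of $\alpha Q^{\rm lo}$ are negligible by (N3).
\[
\begin{array}{l|l|l}
\text{part}&\text{frequency}&\text{bound on }\||R|^{1/2}W\|^2\\\hline
\text{the error just mentioned}&|\partial_p\Omega|\gtrsim c&\alpha^2c^3\\
\text{parallel flexural pairs}&|\Omega|\asymp|K|&\alpha^2\eps/c\\
\text{opposite longitudinal pairs}&|\partial_p\Omega|\gtrsim1&\alpha^2\eps^2\\
\text{two left-moving longitudinal phonons}&|\Omega|\asymp|K|&\alpha^2\eps
\end{array}
\]

There remain the pairs of right-moving longitudinal phonons. We split them using the multiplier $\psi(p/k_1)\psi(p'/k_1)$. The right-moving part of $\rho_x$, cut off in this way, is $-\sqrt{\eps/2}\,u(\varrho_{n_1}(\cdot-\eps x))$. The first piece is therefore $\lambda\alpha\eps^{3/2}\CQ^{n_1}(\phi)/\sqrt{32}$, up to a relative error $O(\eps^2)$. Since $c^2\sqrt{n_1}\to0$, \eqref{e:rel} and (N1) allow us to replace it by $\lambda\CQ^{n_1}(\phi)/\tau$.

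In the second piece $W$ we have $k_1/2\le|p|\le2p_1$. Since $1-v\ll k_1^2$, it follows that $|\Omega|\asymp|K|p^2\ll|p|^3$. We apply \eqref{e:nf}, noting that
\[
\|\chi\|^2\lesssim\alpha^2\int_{k_1/2}^\infty p^{-4}\,dp\prec c^{12/5}\;,\qquad\|\CL_0\chi\|\lesssim\alpha\eps\;.
\]
The first two terms are negligible by (N1) and (N2). Lemma~\ref{lem:S}(b) gives $\||R|^{1/2}\alpha\CA\chi\|^2\prec\alpha^2c^{7/5}$, so (N4) applies to the third. Since $|V|\lesssim|K|$ for these pairs, the fourth has norm $\lesssim\alpha^2\eps/k_1$, and (N1) applies.

We have shown that, up to negligible terms, the integrand is
\[
\CL_0u(\phi)+\CE u(\phi)+\lambda\CQ^{n_1}(\phi)/\tau=(\CL_0-\Gamma-i\Xi)u(\phi)+Y^++\lambda\CQ^{n_1}(\phi)/\tau\;.
\]
By \eqref{e:visc}, the first term on the right is $u(\phi'')/\tau+o(1/\tau)$.
\end{proof}

\subsection{The Boltzmann--Gibbs principle}

\begin{proposition}\label{prop:BG}
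There is a constant $C$, independent of $n$ and $\phi$, such that for each fixed $n\ge1$,
\[
\limsup_{c\to0}\Bigl\|\int_s^t\bigl(\CQ^{n_1}_{t'}(\phi)-\CQ^n_{t'}(\phi)\bigr)\,dt'\Bigr\|_4^2\le C\,\frac{t-s}n\,\|\phi'\|_{L^2}^2\;.
\]
\end{proposition}

\begin{proof}
Let $\Phi=(\tau\Gamma)^{-1}(\CQ^{n_1}-\CQ^n)(\phi)$. On the support of its kernel we have $|k|\vee|k'|\ge\eps n$, so that $\tau\Gamma(k)+\tau\Gamma(k')\gtrsim1$. By \eqref{e:Qn} and \eqref{e:Gamma},
\[
\CD(\Phi)\lesssim\|\phi'\|_{L^2}^2\int_n^{2n_1}\Bigl(\frac1{y^2}+\frac{k_1^{1/2}}{\tau\alpha^2}\Bigr)dy\lesssim\|\phi'\|_{L^2}^2\Bigl(\frac1n+o(1)\Bigr)\;,
\]
because $n_1k_1^{1/2}\approx c^{1/20}$. By Lemma~\ref{lem:J}, each derivative of the kernel costs a factor $\prec c^{-3}$. Thus $\Phi$ is admissible. By \eqref{e:Y} we have $Y^+-Y^-=2\Gamma\Phi$, so the integral in the statement equals $(M^+_{s,t}-M^-_{s,t})/2$. The claim follows from \eqref{e:L4}.
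\end{proof}

\subsection{Identification of the limit}

We use the uniqueness theorem of Gubinelli and Perkowski in the form of the martingale problem given in \cite[Sec.~2.1]{GP}.

\begin{theorem}[\cite{GP}]\label{theo:GP}
Let $(u,\CK)$ be a pair of continuous $\CS'(\R)$-valued processes such that each $u_t$ is a standard white noise. Suppose that the following hold for every $\phi\in\CS$.
\begin{enumerate}
\item $\CK(\phi)$ has zero quadratic variation, and $\CK_t(\phi)=-\lim_n\int_0^t\langle(\varrho_n*u_s)^2,\phi'\rangle\,ds$.
\item The process $u_t(\phi)-u_0(\phi)-\int_0^tu_s(\phi'')\,ds-\lambda\CK_t(\phi)$ is a martingale in the natural filtration, with quadratic variation $2t\|\phi'\|_{L^2}^2$.
\item For every $t_*$, the second property also holds for $(u_{t_*-t},\CK_{t_*-t}-\CK_{t_*})_{t\le t_*}$.
\end{enumerate}
Then $u$ has the law of the stationary Cole--Hopf solution to \eqref{e:SBE}.
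\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Assume first that $L$ is even and $L\asymp c^{-8}$. On $\CG$ we have $\re\bp/\alpha=a+O(c^3)$ and $(\re\br-1)/\alpha=\rho+O(c^{2.7})$. Hence $u^F_t(\phi)-u_t(\phi)\to0$ in probability. The same comparison shows that, for every Schwartz function $\phi$, the variable $u^F_t(\phi)$ is asymptotically Gaussian with variance $\|\phi\|_{L^2}^2$. It therefore suffices to consider test functions whose Fourier transform has compact support.

Set $\CK_t(\phi)=\int_0^t\CQ^{n_1}_s(\phi)\,ds$. For $|t-s|\le1$, Proposition~\ref{prop:BG} with $n\asymp|t-s|^{-1/2}$ and the bound following \eqref{e:Qn} give
\begin{equation}\label{e:K}
\limsup_{c\to0}\|\CK_t(\phi)-\CK_s(\phi)\|_4\le C|t-s|^{3/4}\|\phi'\|_{L^2}\;.
\end{equation}
By \eqref{e:L4} and Proposition~\ref{prop:eq}, the increments of $u(\phi)$ and $M^\pm(\phi)$ are asymptotically bounded in $L^4$ by $C|t-s|^{1/2}\|\phi\|_{H^2}$. Every sequence thus has a subsequence along which the finite-dimensional distributions of $(u,\CK,M^+,M^-)$ converge. By these bounds and Kolmogorov's criterion, the limit extends to all $\phi\in\CS$ and has a continuous $\CS'$-valued version. The same bounds allow us to approximate the time integrals of $u(\phi'')$ and $\CQ^n(\phi)$ by Riemann sums, so these pass to the limit too.

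In the limit, each $u_t$ is a white noise. The first property in Theorem~\ref{theo:GP} follows from Proposition~\ref{prop:BG} and \eqref{e:K}. In particular, $\CK$ is a functional of $u$. The second property follows from Proposition~\ref{prop:eq} and \eqref{e:mart}, applied with $Z$ a bounded Lipschitz function of earlier values of $u$. Finally, \eqref{e:Y} and \eqref{e:visc} give $M^-_{s,t}(\phi)=M^+_{s,t}(\phi)+2\int_s^tu_{t'}(\phi'')\,dt'$ in the limit. Hence
\[
u_s(\phi)-u_t(\phi)-\int_s^tu_{t'}(\phi'')\,dt'-\lambda\bigl(\CK_s(\phi)-\CK_t(\phi)\bigr)=-M^-_{s,t}(\phi)\;,
\]
and the third property follows from the last statement of Proposition~\ref{prop:mart}. This identifies the limit.

It remains to treat arbitrary $L\ge F^{-4}$. Let $n$ be the largest even integer with $2n\le F^{-4}$. We compare the rings of lengths $L$ and $2n$, and write $\mu_L$ and $\mu_{2n}$ for their Gibbs measures. Normalise the transfer kernel $\sK$ so that its top eigenvalue is $1$, with eigenfunction $\mathsf e$.

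For $L'\in\{n,2n\}$, the proof of Lemma~\ref{lem:gauss} shows that $\log\tr\sK^{L'}=L'f_c+o(1)$, with $f_c$ independent of $L'$. Indeed, the Gaussian free energy and the mean of the terms of order $\alpha^2$ are proportional to $L'$ up to $O(c^\infty)$. Writing $\tr\sK^n=1+\sigma$, we deduce that
\[
(1+\sigma)^2=(1+o(1))\tr\sK^{2n}\le(1+o(1))(1+\sigma)\;,
\]
so that $\sigma\to0$. Thus $\sK^{L'}-\mathsf e\otimes\mathsf e\to0$ in trace norm, uniformly over $L'\ge n$. By Cauchy--Schwarz, the marginals of $\mu_L$ and $\mu_{2n}$ on an arc of $n$ bonds are at total variation distance $o(1)$.

Next, let $E$ be an event that concerns two adjacent bonds, and let $\sK_E\le\sK$ be the kernel $\sK$ multiplied by the conditional probability of $E$ given the two angles. Then
\[
\mu_L(E)\le\|\sK_E\sK^{n-1}\|_{\rm HS}\|\sK^{L-n}\|_{\rm HS}\lesssim\bigl(\tr\sK_E\sK^{2n-1}\bigr)^{1/2}\lesssim\mu_{2n}(E)^{1/2}\;.
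\]
By \eqref{e:flux}, the trajectory of the longer ring is therefore also good on the arc, with probability $1-O(c^\infty)$. We couple the two initial conditions so that they agree on the arc centred at the origin with probability $1-o(1)$. Since $\tau\ll n$, Lemma~\ref{lem:cone} and the rapid decay of $\phi$ show that the two versions of $u^F_t(\phi)$ differ by $o(1)$ in probability. This completes the proof.
\end{proof}

\end{document}
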